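\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cov}{\operatorname{Cov}}
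\newcommand{\mmse}{\operatorname{mmse}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Gaussian waves on random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berry's random wave conjecture predicts that the eigenfunctions of a chaotic system look locally like a Gaussian field. Local limits of eigenvectors of random regular graphs are known to be Gaussian, but the corresponding problem for hyperbolic surfaces has remained open. We solve it for random covers of a cusped hyperbolic surface and for the closed surfaces obtained by filling in their cusps: at every eigenvalue above $1/4$, each local limit of eigenfunctions is an eigenfunction of the base plus the Gaussian wave with some variance in $[0,1]$.
\end{abstract}
\maketitle

\section{Introduction}

The random wave model is the standard description of eigenfunctions in quantum chaos. It says that near a typical point, an eigenfunction of a chaotic system resembles a sample of the isotropic Gaussian field with the same wavelength \cite{Berry}.

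Hyperbolic surfaces are the basic test case, and numerical evidence supports the prediction there \cite{HR}. Abert, Bergeron and Le Masson \cite{ABLM} made it precise using Benjamini--Schramm limits, both for high eigenvalues on a fixed surface and for a fixed eigenvalue on surfaces of growing area. The second regime has a discrete counterpart, for which Backhausz and Szegedy \cite{BS19} proved that every local limit of almost eigenvectors of random regular graphs is a Gaussian wave, with some variance in $[0,1]$. To our knowledge no such theorem was known for any family of hyperbolic surfaces, random or deterministic.

We prove it for random covers and their compactifications.

Fix a non-compact hyperbolic surface $X=\G\backslash\HH$ of finite area, with $\G<G=\mathrm{PSL}_2(\R)$. The group $\G$ is free. Each $\rho\in\Hom(\G,\Sym(n))$ defines a cover $X_\rho=\G\backslash(\HH\times[n])$, and a uniformly random $\rho$ gives a {\bf random cover}. Filling in the punctures of $X_\rho$ gives a closed Riemann surface $\overline X_\rho$. With probability tending to $1$ it is connected and has genus of order $n$, and we give it its own hyperbolic metric. When $X$ is the thrice-punctured sphere these are random Belyi surfaces, close relatives of those of Brooks and Makover \cite{BM}.

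Let $\psi$ be a continuous function on a hyperbolic surface $S$ of finite area. Choose a unit tangent vector of $S$ uniformly, and pull $\psi$ back by the covering map $\HH\to S$ that sends a fixed unit tangent vector to the chosen one. The {\bf local law} of $\psi$ is the law of this random element of $C(\HH)$, a space to which we give the topology of locally uniform convergence.

Let $\Delta\ge0$ be the Laplacian. Real functions $\psi_n$ on surfaces $S_n$ are {\bf almost eigenfunctions} with eigenvalue $\lambda$ if
\[
\|\psi_n\|_2^2=\area(S_n)\qquad\text{and}\qquad \|(\Delta-\lambda)\psi_n\|_2=o(\|\psi_n\|_2).
\]
Normalized eigenfunctions whose eigenvalues tend to $\lambda$ are the main example. The {\bf Gaussian wave} $W_\lambda$ is the centered Gaussian field on $\HH$ whose covariance $\Phi_\lambda(x,y)$ is the radial $\lambda$-eigenfunction about $x$ with $\Phi_\lambda(x,x)=1$.

\begin{theorem}\label{T:main}
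There are sets $\mathcal G_n\subset\Hom(\G,\Sym(n))$, of probability tending to $1$, with the following property. For $n$ in an infinite set, let $\rho_n\in\mathcal G_n$, let $S_n$ be $X_{\rho_n}$ or $\overline X_{\rho_n}$, and let $\psi_n$ be almost eigenfunctions on $S_n$ with eigenvalue $\lambda>1/4$. Then the local laws of the $\psi_n$ are tight, and each subsequential limit is the law of
\[
x\mapsto f(hx)+\sigma W_\lambda(x).
\]
Here $f\in L^2(X)$ satisfies $\Delta f=\lambda f$, the element $h\in\G\backslash G$ is uniform and independent of $W_\lambda$, and $\sigma\ge0$ is a constant. Moreover $\|f\|_2^2/\area(X)+\sigma^2\le1$, with equality if and only if the functions $\psi_n^2$ are uniformly integrable along the subsequence.
\end{theorem}

The theorem applies to every sequence of eigenfunctions, with no averaging over the spectrum. The term $f$ is needed because eigenfunctions of $X$ lift to all covers, and it vanishes unless $\lambda$ lies in the discrete set of $L^2$ eigenvalues of $X$. For all other $\lambda>1/4$, convergence to $W_\lambda$ can fail only if $L^2$ mass concentrates on a vanishing proportion of the surface.

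Almost eigenfunctions can concentrate in this way: a radial eigenfunction, cut off slowly inside a large embedded disc, has $\sigma=0$. We expect that exact eigenfunctions lose no mass, but we do not prove this. The same issue is left open in \cite{BS19}.

\subsection{Weak Poisson factors}

Our starting point is an idea of Bowen, Michelen and Perkins \cite{BMP}, who used it to prove a phase transition for hard spheres in $\HH$. They restrict an isometry-invariant process to a discrete free subgroup and compute its {\bf annealed entropy}. This is non-negative for a {\bf weak Poisson factor}, that is, a weak limit of equivariant measurable functions of a Poisson process on the isometry group. It is $-\infty$ for a lattice packing, so the two kinds of process are different.

We apply this test to random eigenfunctions, and find that only Gaussian ones are random-like. In addition to Theorem \ref{T:main} this gives a classification in the plane itself.

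\begin{theorem}\label{T:poisson}
Let $\lambda>1/4$ and let $\varphi$ be a random real solution of $\Delta\varphi=\lambda\varphi$ on $\HH$ with finite variance. If the law of $\varphi$ is a weak Poisson factor, then it is the law of $\sigma W_\lambda$ for a constant $\sigma\ge0$.
\end{theorem}

\subsection{Proof strategy}

Cut $\HH$ into ideal polygons, the translates of a fundamental domain of $\G$. They are arranged in a regular tree. An eigenfunction $\varphi$ has boundary data on the circle at infinity, and each side of a polygon cuts off an arc. The data on an arc are obtained by joining the data on its subarcs, so they satisfy a linear recursion on the tree. We show that up to an error $\eta$ this recursion can be run in dimension $O(\log^2(1/\eta))$.

We then add Gaussian noise that obeys the same recursion, and try to estimate $\varphi$ from the noisy data. For the noisy process, the annealed entropy inequality is nearly an equality. Differentiating it in the signal strength shows that the estimate made from a large ball is almost the same as the estimate made from a single polygon. The local estimate must therefore satisfy the recursion as well.

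A local function of the noise can satisfy the recursion only if it is linear with deterministic coefficients, because all other terms decorrelate too quickly. This means that a posterior covariance is nearly deterministic, on average over the signal strength. Revealing the signal gradually then writes each linear statistic of $\varphi$ as a stochastic integral with a nearly deterministic integrand, which proves that it is Gaussian.

\subsection{Related work and discrete models}

The closest earlier work is \cite{BS19}. Backhausz and Szegedy also add a Gaussian wave and differentiate an entropy inequality, and Proposition \ref{P:local} is modeled on that step. On a tree, two values determine how an eigenvector couples across an edge, so their rigidity problem is finite-dimensional and exact. On a surface the data along a cut are infinite-dimensional, the cut is infinitely long, and any open set determines the whole eigenfunction. We therefore need quantitative estimates, and our rigidity argument is different from theirs. He, Huang and Yau \cite{HHY} proved that edge eigenvectors of random regular graphs converge to the Gaussian wave with variance exactly $1$.

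Earlier results for large hyperbolic surfaces include quantum ergodicity \cite{LS,ABLM}, which concerns quadratic statistics of most eigenfunctions, and bounds on $L^p$ norms \cite{GLST}. Hide and Magee \cite{HM} proved that random covers have a near optimal spectral gap, using a theorem of Bordenave and Collins \cite{BC} that we also need.

Annealed entropy is due to Bowen \cite{Bowen}, and the language of typical processes comes from \cite{BS18,BBS}. We use boundary realizations of tempered representations, as in the work of Hebisch, Kuhn and Steger \cite{HKS}. Our last step is an instance of Eldan's stochastic localization \cite{Eldan}; martingales with nearly deterministic covariation were used to prove central limit theorems in \cite{EMZ}.

\subsection{Outline of the paper}

\begin{itemize}
\item \S\ref{S:prelim} introduces the tree, the representations we need, and typical actions.
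\item \S\ref{S:boundary} constructs the boundary data of a typical wave and finds its covariance.
\item \S\ref{S:recursion} builds the finite-dimensional recursion.
\item \S\ref{S:entropy} uses annealed entropy to show that posterior means are local.
\item \S\ref{S:gauss} shows that typical waves are Gaussian.
\item \S\ref{S:proofs} deduces Theorems \ref{T:main} and \ref{T:poisson}.
\item \S\ref{S:open} lists some open problems.
\end{itemize}

\section{Preliminaries}\label{S:prelim}

For a random variable or vector, $\|\cdot\|$ denotes the $L^2$ norm.

\subsection{The tree of polygons}

Let $r\ge2$ be the rank of $\G$ and put $d=2r$. Cutting $X$ along disjoint geodesics between cusps gives a fundamental domain $\mathcal D$ that is an ideal $d$-gon, whose side pairings freely generate $\G$. The dual graph of the tiling $\{\g\mathcal D\}$ is the Cayley tree of $\G$. We write $o$ for the identity vertex and $|\g|$ for word length.

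For a directed edge $e=(v,w)$, let $\bar e=(w,v)$, and let $I_e\subset\partial\HH$ be the arc cut off by the common side of the two polygons, on the side of $w$. The {\bf children} of $e$ are the edges $(w,w')$ with $w'\ne v$. Up to endpoints, their arcs partition $I_e$. An edge has {\bf depth} $i$ if it points away from $o$ and its tail is at distance $i$ from $o$. The arcs of the edges of a given depth partition the circle. Let $\cE$ be the set of the $d$ edges of depth $0$. Every directed edge is $\g e$ for a unique $\g\in\G$ and $e\in\cE$.

Let $B_j(v)$ be the ball of radius $j$ about $v$, let $B_j=B_j(o)$, and for $e=(v,w)$ put
\[
E_j(e)=B_j(v)\cup B_j(w)=B_{j+1}(v)\cap B_{j+1}(w).
\]
For a $\G$-invariant function $h$ on finite subtrees, define
\[
F_j[h]=\frac12\sum_{e\in\cE}h(E_j(e))-(d-1)h(B_j),\qquad
F_j^*[h]=h(B_{j+1})-\frac12\sum_{e\in\cE}h(E_j(e)).
\]
If $h$ is submodular on intersecting subtrees, then $h(E_{j+1}(e))\le 2h(B_{j+1})-h(E_j(e))$, and so
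\begin{equation}\label{E:twoF}
F_j^*[h]\ge F_{j+1}[h].
\end{equation}
If $h$ counts the vertices of a subtree, or its edges in a given $\G$-orbit, then $F_j[h]=1$. This follows by double counting, since a subtree with $k$ vertices meets $(d-1)k+1$ edges. When $h$ is the Shannon entropy of the marginals of an invariant process, $\inf_jF_j[h]$ is its annealed entropy.

\subsection{The principal series}

Write $\lambda=\frac14+\nu^2$ with $\nu>0$. Let $x_0$ be the center of the disc model and $\sP(x,\theta)$ the Poisson kernel. In $\cH=L^2(\partial\HH)$, with normalized Lebesgue measure, consider the unit vectors
\[
g_x=\sP(x,\cdot)^{1/2+i\nu},\qquad x\in\HH.
\]
They span a dense subspace, and $\langle g_x,g_y\rangle=\Phi_\lambda(x,y)$ is real. The spherical principal series representation $\pi$ of $G$ on $\cH$ satisfies $\pi(h)g_x=g_{hx}$ and $\pi(h)\one_I\pi(h)^{-1}=\one_{hI}$ for every arc $I$. In any upper half-plane coordinates we may identify $\cH$ with $L^2(\R)$, compatibly with multiplication by indicators, so that
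\begin{equation}\label{E:line}
g_x(t)=c_0\,\bigl(\Im x/|t-x|^2\bigr)^{1/2+i\nu}
\end{equation}
for a normalizing constant $c_0$.

\begin{fact}[Cowling--Steger \cite{CS}]\label{F:CS}
The restriction of $\pi$ to a lattice of $G$ is irreducible.
\end{fact}

\subsection{Tempered representations}

A unitary representation $\kappa$ of $\G$ is {\bf tempered} if, for each $a\in\C[\G]$, the norm $\|\kappa(a)\|$ is at most the norm $\|a\|_{\rm reg}$ of $a$ on $\ell^2(\G)$. Haagerup's inequality \cite{Haa} then gives
\begin{equation}\label{E:Haa}
\Bigl\|\sum_{|\g|=i}a_\g\kappa(\g)\Bigr\|\le(i+1)\Bigl(\sum_{|\g|=i}|a_\g|^2\Bigr)^{1/2}.
\end{equation}

\begin{fact}\label{F:boundary}
A tempered representation on a separable space is contained in a separable unitary representation $\tilde\kappa$ that carries a projection-valued measure $\sE$ on $\partial\HH$ with $\tilde\kappa(\g)\sE(I)\tilde\kappa(\g)^{-1}=\sE(\g I)$.
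\end{fact}

Indeed, $C_r^*(\G)$ is a subalgebra of the reduced crossed product $C(\partial\HH)\rtimes_r\G$, and a representation of a $C^*$-subalgebra extends to the larger algebra on a larger space \cite[2.10.2]{Dix}.

Put $D(\g)=\dist(x_0,\g x_0)$ and $\Xi(\g)=\int\sP(\g x_0,\theta)^{1/2}d\theta$. Recall that $\Xi(\g)\le C(1+D(\g))e^{-D(\g)/2}$.

\begin{lemma}\label{L:decay}
Let $\beta(\g)=\langle\kappa(\g)v,w\rangle$, where $\kappa$ is tempered and $v,w$ are unit vectors. For $N\ge2$,
\[
\sum_{|\g|\le2N}\Xi(\g)|\beta(\g)|^2\le C\log^2N,
\]
where $C$ depends only on $\G$.
\end{lemma}

\begin{proof}
Consider the $\g$ with $D\le D(\g)<D+1$. Let $J_\g$ be the arc of length $Ce^{-D/2}$ centered at the direction of $\g x_0$. For a suitable $C$, the map $\g$ sends the complement of $J_{\g^{-1}}$ into $J_\g$. Fact \ref{F:boundary} gives
\[
|\beta(\g)|\le\|\sE(J_{\g^{-1}})v\|+\|\sE(J_\g)w\|.
\]
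For a fixed $\theta$, the points $\g x_0$ with $\theta\in J_\g$ lie in a region whose unit neighborhood has area $O(e^{D/2})$. The orbit of $x_0$ is uniformly discrete, so there are $O(e^{D/2})$ such points. Thus the sum of $|\beta(\g)|^2$ over this range of $\g$ is $O(e^{D/2})$, and the terms with $D(\g)\le8\log N$ contribute $O(\log^2N)$. The other terms have $\Xi(\g)\le CN^{-4}\log N$, while $\sum_{|\g|\le2N}|\beta(\g)|^2\le CN^3$ by \eqref{E:Haa}.
\end{proof}

\subsection{Typical actions}

Let $\mathtt A$ be a finite set and $\rho\in\Hom(\G,\Sym(n))$. The {\bf empirical measure} of $z\in\mathtt A^{[n]}$ is the law of $(z(\rho(\g)^{-1}i))_{\g\in\G}$ for uniform $i\in[n]$. Write $F_j(z)$ for $F_j[H]$, where $H$ is the Shannon entropy of the marginals of this measure. A sequence $(\rho_n)$ is {\bf good} if:
\begin{enumerate}
\item[(G1)] for each $\g\ne o$, the permutation $\rho_n(\g)$ has $o(n)$ fixed points;
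\item[(G2)] for each $a\in\C[\G]$, the norm of $\rho_n(a)$ on mean-zero vectors is at most $\|a\|_{\rm reg}+o(1)$;
\item[(G3)] for all $\mathtt A$, $j$ and $\eps>0$, if $n$ is large then $\#\{z\in\mathtt A^{[n]}:F_j(z)\le t\}\le e^{n(t+\eps)}$ for all $t\in\R$.
\end{enumerate}

\begin{fact}\label{F:good}
There are sets $\mathcal G_n$ of probability tending to $1$ such that every sequence $\rho_n\in\mathcal G_n$ is good.
\end{fact}

\begin{proof}
By a diagonal argument it suffices that each of countably many conditions holds in probability. For (G1) this is elementary, and for (G2) it is the theorem of Bordenave and Collins \cite{BC}. For (G3), the expected number of $z$ with prescribed marginals on the sets $E_j(e)$ is at most $n^{O(1)}e^{nF_j(z)}$. This is the count in \cite{Bowen}, applied to the alphabet $\mathtt A^{B_j}$. There are $n^{O(1)}$ possible marginals, so Markov's inequality gives (G3).
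\end{proof}

Let $\G$ act on a standard probability space $\Omega$, preserving the measure, and let $\kappa(\g)u=u\circ\g^{-1}$. A sequence $z_n\in\mathtt A^{[n]}$ {\bf models} a measurable function $u:\Omega\to\mathtt A$ if its empirical measures converge to the law of $(\kappa(\g)u)_\g$.

\begin{definition}
The action is {\bf typical} if there is a good sequence along which every finite-valued measurable function has a model. A {\bf typical wave} is a random real solution $\varphi$ of $\Delta\varphi=\lambda\varphi$, defined on a typical action, such that
\[
\varphi(\g x)=\kappa(\g)\varphi(x),\qquad\EE\varphi(x)=0,\qquad\EE\int_{\mathcal D}\varphi^2<\infty.
\]
\end{definition}

The set of laws on $\mathtt A^\G$ that have models is closed. So for a continuous action on a Polish space, it suffices to model functions whose level sets have null boundary; compare \cite[\S6]{BMP}.

For a typical action, $\kappa$ is tempered on the mean-zero subspace $L^2_0(\Omega)$. To see this, apply (G2) to a model of a finite-valued $u\in L^2_0(\Omega)$ and pass to the limit, obtaining $\|\kappa(a)u\|\le\|a\|_{\rm reg}\|u\|$.

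\section{The boundary data of a typical wave}\label{S:boundary}

This section shows that a typical wave has the covariance of a multiple of $W_\lambda$, and that its boundary data on any one arc determine it stably.

\subsection{The covariance}

\begin{proposition}\label{P:cov}
Let $\varphi$ be a typical wave. There is a bounded $\G$-equivariant linear map $b:\cH\to L_0^2(\Omega;\C)$ with $b(g_x)=\varphi(x)$, and $b^*b=\sigma^2$ for a constant $\sigma\ge0$. In particular $\EE\varphi(x)\varphi(y)=\sigma^2\Phi_\lambda(x,y)$.
\end{proposition}

\begin{proof}
By elliptic regularity, $\varphi$ is a smooth equivariant map from $\HH$ to $L^2_0(\Omega)$. Since $X$ is complete, integration by parts gives
\begin{equation}\label{E:energy}
\int_X\|\nabla\varphi\|^2=\lambda\int_X\|\varphi\|^2<\infty.
\end{equation}
Apply Fact \ref{F:boundary}, and write the larger space as a direct integral over $(\partial\HH,\mathsf m)$ that diagonalizes $\sE$. For $\mathsf m$-almost every $\theta$, the component $\varphi_\theta$ is a Hilbert-space-valued eigenfunction on $\HH$.

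We claim that $\varphi_\theta$ is constant on the horocycles at $\theta$. Let $Z_\theta=-\nabla\log\sP(\cdot,\theta)$. This is a unit vector field, and $\nabla Z_\theta=Z_\theta^\perp\otimes Z_\theta^\perp$, where $Z_\theta^\perp$ is a unit vector tangent to the horocycle. If $\mathsf g$ denotes the metric, the tensor
\[
T_\theta=\Re\langle d\varphi_\theta,d\varphi_\theta\rangle-\tfrac12\bigl(|\nabla\varphi_\theta|^2-\lambda|\varphi_\theta|^2\bigr)\mathsf g
\]
is divergence free. Therefore
\[
\operatorname{div}(T_\theta Z_\theta)=|Z_\theta^\perp\varphi_\theta|^2-\tfrac12\bigl(|\nabla\varphi_\theta|^2-\lambda|\varphi_\theta|^2\bigr).
\]
The vector field $\int T_\theta Z_\theta\,d\mathsf m(\theta)$ is $\G$-invariant, by the covariance of $\sE$. It and its divergence are integrable on $X$, so the divergence has integral zero \cite{Gaf}. By \eqref{E:energy}, $\int_X\int|Z_\theta^\perp\varphi_\theta|^2d\mathsf m=0$, which proves the claim.

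The eigenvalue equation is now an ordinary differential equation, and so
\[
\varphi_\theta(x)=\sP(x,\theta)^{1/2+i\nu}\beta_+(\theta)+\sP(x,\theta)^{1/2-i\nu}\beta_-(\theta).
\]
Each summand is a fixed linear combination of $\varphi_\theta$ and $Z_\theta\varphi_\theta$. Hence the non-negative harmonic functions $x\mapsto\int\sP(x,\theta)|\beta_\pm(\theta)|^2d\mathsf m(\theta)$ are finite and $\G$-invariant. They are constant because $X$ has finite area. By uniqueness of the Poisson representation, $|\beta_\pm|^2d\mathsf m=c_\pm\,d\theta$ for constants $c_\pm$. Since $\Phi_\lambda$ is real, the vectors $g_x$ and $\overline{g_x}$ have the same inner products. It follows that
\[
\Bigl\|\sum_ka_k\varphi(y_k)\Bigr\|\le(\sqrt{c_+}+\sqrt{c_-})\Bigl\|\sum_ka_kg_{y_k}\Bigr\|
\]
for all finite sums. So $b$ is well defined, bounded and equivariant, and $b^*b$ is a scalar by Fact \ref{F:CS}.
\end{proof}

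\subsection{Recovering a real wave from one arc}

\begin{lemma}\label{L:holder}
Let $I$ be an arc with non-empty interior and let $x\in\HH$. There are a compact set $K\subset\HH$ and constants $C$ and $0<a\le1$ with the following property. If $T$ is a linear contraction from $\cH$ to a complex $L^2$ space and $Tg_y$ is real for every $y$, then
\[
\|Tg_x\|\le C\sup_{y\in K}\|T(\one_Ig_y)\|^a.
\]
\end{lemma}

\begin{proof}
Choose upper half-plane coordinates with $x=i$ and $(-t_0,t_0)\subset I$ for some $t_0>0$. Let $\Sigma=[\log t_0-2,\log t_0-1]$ and $K=\{ie^z:z\in\Sigma\}\cup\{i\}$, and put $\eps=\sup_{y\in K}\|T(\one_Ig_y)\|\le1$. The function
\[
R(y)=c_0\,T\bigl(\one_{I^c}(t)\,(t^2+y^2)^{-1/2-i\nu}\bigr)
\]
is even and holomorphic on $\C\setminus\{it:|t|\ge t_0\}$. By \eqref{E:line}, $T(\one_{I^c}g_{iy})=y^{1/2+i\nu}R(y)$ for $y>0$. Next,
\[
V(z)=e^{i\nu z}R(e^z)-e^{-i\nu z}\overline{R(e^{\bar z})}
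\]
is holomorphic on $\{\Re z<\log t_0\}$. Both functions are locally bounded, uniformly in $T$.

For $z\in\Sigma$ and $y=e^z$, the reality of $Tg_{iy}$ gives $V(z)=-2iy^{-1/2}\Im T(\one_Ig_{iy})$. So $\|V\|\le C\eps$ on $\Sigma$. By the two-constants theorem, $\|V\|\le C\eps^{a'}$ on $\Sigma+i\pi$ for some $a'>0$. As $R$ is even,
\[
e^{\pi\nu}V(z)-V(z+i\pi)=2\sinh(\pi\nu)\,e^{i\nu z}R(e^z).
\]
Since $\nu>0$, we get $\|R\|\le C\eps^{a'}$ on $e^\Sigma$. A second use of the two-constants theorem gives $\|R(1)\|\le C\eps^a$. Finally, $\|Tg_x\|\le\|R(1)\|+\eps$.
\end{proof}

\section{A finite-dimensional recursion}\label{S:recursion}

Here we compress the boundary data on each arc to a few coordinates. Until the end of \S\ref{S:gauss}, $\varphi$ is a typical wave with $\sigma=1$. Fix a compact set $K\subset\HH$, let $\eta>0$ be small, and put $\ell=\log(1/\eta)$. Constants may depend on $K$ but never on $\eta$.

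\begin{lemma}\label{L:spaces}
There are subspaces $U_e\subset L^2(I_e)$ of dimension at most $C\ell^2$, with $U_{\g e}=\pi(\g)U_e$, whose orthogonal projections $\Pi_e$ satisfy
\[
\|\one_{I_c}g_x-\Pi_cg_x\|\le\eta^{10}\|\one_{I_c}g_x\|
\]
for all $x\in K$ and all edges $c$ of depth at most $\eta^{-2}$.
\end{lemma}

\begin{proof}
Fix $e\in\cE$ and choose upper half-plane coordinates with $I_e=(0,\infty)$. Let $c=\g e$ have depth at most $\eta^{-2}$, and put $y=\g^{-1}x$. We must approximate $\one_{I_e}g_y$.

The polygon $\g^{-1}\mathcal D$ lies in $\{\Re\le0\}$ and $y$ is within a bounded distance of it. So $\arg y\ge\alpha$ for a constant $\alpha\in(0,1)$. The point $\infty$ is a cusp. Hence $\Im y$ is bounded, and the tiling has a periodic family of vertical sides. At most $\eta^{-2}+C$ of them separate $y$ from $\mathcal D$, so $|y|\le C\eta^{-2}$. The same argument at the cusp $0$ gives $|y|\ge\eta^2/C$.

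By \eqref{E:line}, $g_y$ extends holomorphically to the sector $|\arg t|<\alpha/2$, where $|g_y(t)|^2$ is comparable to $\Im y/(|t|+|y|)^2$. The part of $(0,\infty)$ outside $[\eta^{30},\eta^{-30}]$ therefore carries a proportion $O(\eta^{28})$ of $\|\one_{I_e}g_y\|^2$. Cover $[\eta^{30},\eta^{-30}]$ by $O(\ell)$ consecutive intervals of the form $[t,(1+\alpha/20)t]$. On each one, a Taylor polynomial of degree $C\ell$ approximates $g_y$ with relative error $\eta^{11}$. Let $U_e$ consist of the functions that are polynomials of this degree on each interval and vanish elsewhere.
\end{proof}

Put $M=\sum_{e\in\cE}\dim U_e\le C\ell^2$. Let $Q_i$ be the projection $\sum\Pi_c$, the sum being over edges of depth $i$. By telescoping,
\begin{equation}\label{E:cascade}
\|Q_i\cdots Q_0g_x-g_x\|\le(i+1)\eta^{10}\qquad(x\in K,\ i\le\eta^{-2}).
\end{equation}

A {\bf field} is a $\G$-equivariant family $m=(m_e)$, in which $m_e$ is a square-integrable random linear functional on $U_e$. We regard the dual $U_e^*$ as a real Euclidean space. Write $m_v=(m_e)_{e\text{ has tail }v}$, a random vector in $\R^{2M}$, and set
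\[
\|m\|=\|m_o\|,\qquad m(g)=\sum_{e\in\cE}m_e(\Pi_eg)\quad(g\in\cH).
\]
Define an operator $A$ on fields by
\[
(Am)_e(u)=\sum_{c\text{ child of }e}m_c(\Pi_cu),\qquad u\in U_e.
\]
The map $A_e:(m_c)_c\mapsto(Am)_e$ is a contraction. Hence
\[
C_e=\bigl(1-(1-\eta)^2A_eA_e^*\bigr)^{1/2}\ge\sqrt\eta.
\]

The {\bf signal} is the field $\mu$ given by
\[
\mu_e(u)=\sum_{i\ge0}\eta(1-\eta)^i\,b(Q_i\cdots Q_0u)\qquad(e\in\cE,\ u\in U_e).
\]
It has mean zero and satisfies $\mu_e=(1-\eta)(A\mu)_e+\eta\,b|_{U_e}$. Define a field $\delta$ by
\begin{equation}\label{E:murec}
\mu_e=(1-\eta)(A\mu)_e+C_e\delta_e.
\end{equation}
Since $b$ is an isometry,
\begin{equation}\label{E:musize}
\|\mu\|^2\le M,\qquad\|\delta\|^2\le\eta M,\qquad\|\mu-A\mu\|\le C\eta\sqrt M.
\end{equation}
For $e\in\cE$, multiplication by $\one_{I_e}$ commutes with each $Q_i$. So \eqref{E:cascade} gives, for small $\eta$,
\begin{equation}\label{E:muapprox}
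\|\mu_e(\Pi_eg_x)-b(\one_{I_e}g_x)\|\le\eta\qquad(e\in\cE,\ x\in K).
\end{equation}

To define the noise, enlarge $\Omega$ by independent standard Gaussian vectors $\zeta_e\in U_e^*$, one for each directed edge. We keep $\omega$ for the original coordinate. The representation on mean-zero functions is still tempered, as only a multiple of the regular representation has been added. The {\bf noise} is the field $\xi=\sum_{i\ge0}(1-\eta)^iA^i(C_e\zeta_e)_e$. The terms are orthogonal, the series converges, and
\begin{equation}\label{E:xirec}
\xi_e=(1-\eta)(A\xi)_e+C_e\zeta_e.
\end{equation}
By the choice of $C_e$, each $\xi_e$ is standard Gaussian. It depends only on the vectors $\zeta_c$ at $e$ and its descendants.

\section{Annealed entropy makes posterior means local}\label{S:entropy}

For $s\ge0$ we observe the field $Y=\xi+\sqrt s\,\mu$. For a finite subtree $\Lambda$, put $Y_\Lambda=(Y_v)_{v\in\Lambda}$ and write $\EE[\,\cdot\,|\Lambda]$ for conditional expectation given $Y_\Lambda$. Define $G_j(s)\ge0$ by
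\[
G_j(s)^2=\sum_{e=(o,w)\in\cE}\Bigl(\bigl\|\EE[\mu_e|E_j(e)]-\EE[\mu_e|B_j(w)]\bigr\|^2+\bigl\|\EE[\mu_e|B_{j+1}]-\EE[\mu_e|E_j(e)]\bigr\|^2\Bigr).
\]
This section proves that these increments are small, uniformly in the radius.

\begin{proposition}\label{P:local}
For all $j\ge0$ and $S>0$ we have $\int_0^SG_j(s)^2\,ds\le CS\eta M$.
\end{proposition}

We first change coordinates. The vector $Y_\Lambda$ lists $Y_e$ for the edges leaving $\Lambda$ and for the directed edges inside $\Lambda$. For each inside edge, replace $Y_e$ by
\[
C_e^{-1}\bigl(Y_e-(1-\eta)(AY)_e\bigr)=\zeta_e+\sqrt s\,\delta_e.
\]
This is an invertible triangular transformation. The vectors $\xi_e$ on leaving edges and $\zeta_e$ on inside edges are independent and standard. So observing $Y_\Lambda$ is the same as observing $\sqrt s\,m(\Lambda)$ in standard Gaussian noise, where
\[
m(\Lambda)=\bigl((\mu_e)_{e\text{ leaves }\Lambda},\ (\delta_e)_{e\text{ inside }\Lambda}\bigr).
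\]
Let $h$ denote differential entropy, and let $h_0$ be its value for a standard Gaussian in $\R^{2M}$. Then
\begin{equation}\label{E:noiseent}
h(\xi_\Lambda)=|\Lambda|h_0+\sum_{e\text{ inside }\Lambda}\log\det C_e,\qquad\text{so}\qquad F_j[h(\xi_\cdot)]=h_*:=h_0+\sum_{e\in\cE}\log\det C_e.
\end{equation}
Put $\mathcal I_s(\Lambda)=h(Y_\Lambda)-h(\xi_\Lambda)$. This is the mutual information between $\omega$ and $Y_\Lambda$.

\subsection{The entropy inequality}

\begin{lemma}\label{L:entropy}
For all $j$ and $s$ we have $F_j[\mathcal I_s]\ge0$ and $F_j^*[\mathcal I_s]\ge0$.
\end{lemma}

\begin{proof}
Differential entropy is submodular, and by \eqref{E:noiseent} the function $h(\xi_\Lambda)$ is modular on intersecting subtrees. By \eqref{E:twoF}, it therefore suffices to prove $F_j[h(Y_\cdot)]\ge h_*$. We construct random models of $Y$ with entropy $h_*$ per vertex and apply (G3).

The matrices $A_e$ and $C_e$ depend only on the orbit of $e$. So they define operators $A$ and $\mathsf C$, of bounded norm, on labelings of the directed edges of the Schreier graph of $\rho_n$. Fix $k$, and let $\zeta^{(n)}$ be a standard Gaussian labeling. Put
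\[
\xi^{(n)}=p_k\bigl((1-\eta)A\bigr)\mathsf C\zeta^{(n)},\qquad p_k(z)=\exp\Bigl(\sum_{i=1}^k\frac{z^i}i\Bigr).
\]
A diagonal block of $A^i$ vanishes unless there is a closed non-backtracking walk of length $i$ through the edge. By (G1), $\operatorname{tr}A^i=o(n)$. So the logarithm of $\det p_k((1-\eta)A)$ is $o(n)$, and $h(\xi^{(n)})=nh_*+o(n)$.

The power series of $p_k$ converges in operator norm. By (G1), the empirical measure of $\xi^{(n)}$ converges in probability, together with its second moments, to the law of the field defined by the same formula on the tree. The Taylor coefficients of $p_k$ lie in $[0,1]$ and equal $1$ up to order $k$. Thus this field tends to $\xi$ in $L^2$ as $k\to\infty$.

Let $\mu'$ be a finite-valued approximation of $\mu_o$, let $z_n$ be a model of it, and put $Y^{(n)}=\xi^{(n)}+\sqrt s\,z_n$. Divide $\R^{2M}$ into cubes of side $\tau$. Let $q$ record the cube containing a point, except that all cubes missing the ball of radius $R$ receive one common symbol. The discrete entropy of a random vector quantized in cubes of side $\tau$ is at least its differential entropy minus its dimension times $\log\tau$. Therefore
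\[
H\bigl(q(Y^{(n)})\bigr)\ge n\bigl(h_*-2M\log\tau-\eps(R)-o(1)\bigr).
\]
Here $\eps(R)$ is the cost of merging the distant cubes. They have average probability $p=O(R^{-2})$, and the second moment bound makes the cost $O(p\log(1/p))$. So for fixed $\tau$ we have $\eps(R)\to0$, uniformly as $k\to\infty$ and $\mu'\to\mu_o$.

On the other hand, (G3) gives $H(z)\le n\,\EE F_j(z)+o(n)$ for any random labeling $z$ with a fixed finite alphabet. Let $n\to\infty$, then $k\to\infty$ and $\mu'\to\mu_o$, and then $R\to\infty$. We obtain
\[
F_j\bigl[H(\lfloor Y_\cdot/\tau\rfloor)\bigr]\ge h_*-2M\log\tau.
\]
Each $Y_\Lambda$ has a bounded density and a finite second moment. So $H(\lfloor Y_\Lambda/\tau\rfloor)+2M|\Lambda|\log\tau\to h(Y_\Lambda)$ as $1/\tau\to\infty$ through the integers \cite{Renyi}. Since $F_j[\,|\cdot|\,]=1$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{P:local}}

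Write $\mmse(Z|\Lambda)=\|Z-\EE[Z|\Lambda]\|^2$. The identity of Guo, Shamai and Verd\'u \cite{GSV}, which holds for every square-integrable signal, states that
\[
2\frac{d}{ds}\mathcal I_s(\Lambda)=\mmse(m(\Lambda)|\Lambda).
\]
For $e\in\cE$, split the signal in $E_j(e)$ as
\[
m(E_j(e))=(\delta_e,\delta_{\bar e},m^e,m^{\bar e}),
\]
where $m^e$ lists the entries beyond the head of $e$ and $m^{\bar e}$ those beyond its tail. Then $m(B_{j+1})$ is the concatenation of the lists $(\delta_e,\delta_{\bar e},m^e)$ over $e\in\cE$. Also, each $m^{\bar e}$ is part of $m(B_j)$, and each entry of $m(B_j)$ occurs in exactly $d-1$ of them. Reversal permutes the orbits of directed edges, so invariance gives
\begin{align*}
2\frac d{ds}F_j[\mathcal I_s]&\le\|\delta\|^2-\sum_{e\in\cE}\bigl(\mmse(m^{\bar e}|B_j)-\mmse(m^{\bar e}|E_j(e))\bigr),\\
2\frac d{ds}F^*_j[\mathcal I_s]&\le2\|\delta\|^2-\sum_{e\in\cE}\bigl(\mmse(m^e|E_j(e))-\mmse(m^e|B_{j+1})\bigr).
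\end{align*}
Since $B_j\subset E_j(e)\subset B_{j+1}$, each summand is the squared norm of the difference of the two conditional expectations. Both functionals vanish at $s=0$ and are non-negative at $s=S$ by Lemma \ref{L:entropy}. So the two sums together have integral at most $3S\|\delta\|^2$ over $[0,S]$.

Iterating \eqref{E:murec} writes $\mu_e$ as a linear function of $(\delta_e,m^e)$. By \eqref{E:xirec}, the same linear map sends a standard Gaussian vector to the standard Gaussian $\xi_e$, so it is a contraction. The same holds for $\bar e$. By invariance, $\int_0^SG_j^2\le CS\|\delta\|^2$, and \eqref{E:musize} completes the proof.\qed

\section{Typical waves are Gaussian}\label{S:gauss}

This section proves the classification on which both main theorems rest.

\begin{theorem}\label{T:typical}
Every typical wave with $\lambda>1/4$ has the law of $\sigma W_\lambda$ for a constant $\sigma\ge0$.
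\end{theorem}

By Proposition \ref{P:cov} we may assume $\sigma=1$, and it suffices to show that a given real linear combination $L=\sum_pa_p\varphi(y_p)$ is Gaussian. Put $g=\sum_pa_pg_{y_p}$, so that $L=b(g)$.

Fix an edge $e_0=(o,w_0)\in\cE$. Apply Lemma \ref{L:holder} to each point $y_p$ and each of the arcs $I_{e_0}$ and $I_{\bar e_0}$. Let $a$ be the smallest resulting exponent, and let $K_0$ be the union of the resulting compact sets and the points $y_p$. We use \S\ref{S:recursion} with $K=K_0\cup w_0^{-1}K_0$. Then \eqref{E:muapprox} holds on $K_0$ for both $e_0$ and $\bar e_0$, and $\|\mu(g)-L\|\le C\eta$.

Fix $S>1$. Constants may now depend on $L$ and $S$. For a given $s$, define fields $\hat\mu^j$ and real random variables $\hat L^j$ by
\[
\hat\mu^j_v=\EE[\mu_v|B_j(v)],\qquad\hat L^j=\Re\hat\mu^j(g).
\]
The local estimate $\hat L^0$ is a function of $Y_o=\xi_o+\sqrt s\,\mu_o$. Let $N=\lfloor\eta^{-a/8}\rfloor$ and $\bar A=\frac1N\sum_{j<N}A^j$.

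\subsection{The local estimate satisfies the recursion}

We will use the following form of \eqref{E:Haa}. If $m$ is a mean-zero field and $u\in\cH$, then
\begin{equation}\label{E:Haafield}
\Bigl\|\sum_{c\text{ of depth }i}m_c(\Pi_cu)\Bigr\|\le(i+1)\|u\|\,\|m\|.
\end{equation}
To prove it, apply \eqref{E:Haa} to each coordinate of $m_o$ in an orthonormal basis, and use Cauchy--Schwarz. Taking $u=Q_i\cdots Q_0g$ gives $\|(A^im)(g)\|\le C(i+1)\|m\|$.

\begin{lemma}\label{L:fixed}
There is $c>0$ such that $\int_0^S\|\hat L^0-\Re(\bar A\hat\mu^0)(g)\|\,ds\le\eta^c$ for small $\eta$.
\end{lemma}

\begin{proof}
Consider the contractions
\[
T_1=\bigl(\EE[\,\cdot\,|E_j(e_0)]-\EE[\,\cdot\,|B_j]\bigr)\circ b,\qquad
T_2=\bigl(\EE[\,\cdot\,|B_{j+1}]-\EE[\,\cdot\,|E_j(e_0)]\bigr)\circ b.
\]
They send each $g_y$ to a real random variable. By \eqref{E:muapprox} and the definition of $G_j$, both $\|T_1(\one_{I_{\bar e_0}}g_y)\|$ and $\|T_2(\one_{I_{e_0}}g_y)\|$ are at most $G_j+\eta$ for $y\in K_0$. Lemma \ref{L:holder} gives
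\begin{equation}\label{E:step}
\|\hat L^{j+1}-\hat L^j\|\le\|T_1g\|+\|T_2g\|+C\eta\le C(G_j+\eta)^a.
\end{equation}

For $e=(o,w)$ we have $(A\hat\mu^j)_e=\EE[(A\mu)_e|B_j(w)]$. Hence \eqref{E:musize} gives
\[
\|\hat\mu^{j+1}-A\hat\mu^j\|\le2G_j+C\eta\sqrt M.
\]
Telescoping and using \eqref{E:Haafield}, we find for $j<N$ that
\[
\|\hat\mu^j(g)-(A^j\hat\mu^0)(g)\|\le CN\sum_{i<N}\bigl(G_i+\eta\sqrt M\bigr).
\]
Combine this with \eqref{E:step}, average over $j<N$, and integrate in $s$. By Proposition \ref{P:local}, the integral in the lemma is at most $CN(\eta M)^{a/2}+CN^2(\eta M)^{1/2}$. Since $M\le C\ell^2$, this is at most $\eta^c$.
\end{proof}

\subsection{The recursion removes nonlinear noise}

\begin{lemma}\label{L:chaos}
Let $k=k(\omega,\xi_o)$ be real and square-integrable. Suppose that $k$ is orthogonal to all functions of $\omega$ and to the coordinates of $\xi_o$. Then for every mean-zero field $m$,
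\[
\bigl|\EE[k\cdot(\bar Am)(g)]\bigr|\le CMN^{-1/2}\log N\;\|k\|\,\|m\|.
\]
\end{lemma}

\begin{proof}
Assume $\|k\|=\|m\|=1$. By \eqref{E:cascade} and \eqref{E:Haafield}, we may replace $(\bar Am)(g)$ by $\frac1N\sum_cm_c(\Pi_cg)$, summed over edges of depth less than $N$, at a cost of $CN^2\eta^{10}$. Write $c=\g e$ with $e\in\cE$, and translate each term by $\g^{-1}$. The expectation becomes $\sum_{e\in\cE}\EE\,m_e(\Pi_eu_e)$, where
\[
u_e=\frac1N\sum_{\g:\ \g e\text{ has depth}<N}\bigl(\kappa(\g^{-1})k\bigr)\,\one_{I_e}\pi(\g^{-1})g.
\]
Its squared modulus is at most $\sum_e\EE\|u_e\|_{\cH}^2$. Expand this as a sum over pairs $\g,\g'$ and put $\tau=\g\g'^{-1}$. Since the arcs of each depth partition the circle and $g$ is bounded,
\begin{align}
\sum_e\EE\|u_e\|_{\cH}^2&\le\frac1{N^2}\sum_{|\tau|\le2N}|\langle k,\kappa(\tau)k\rangle|\sum_{c\text{ of depth}<N}\int_{I_c}|g|\,|\pi(\tau)g|\notag\\
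&\le\frac CN\sum_{|\tau|\le2N}\Xi(\tau)\,|\langle k,\kappa(\tau)k\rangle|.\label{E:ue}
\end{align}

Expand $k$ in Hermite polynomials of $\xi_o$. By hypothesis $k=\alpha(\omega)\cdot\xi_o+k'$, where $\EE\alpha=0$ and $k'$ has only terms of degree at least $2$. Let $\mathsf r(\tau)$ be the matrix of covariances between the coordinates of $\xi_o$ and those of $\kappa(\tau)\xi_o$. It is a contraction. Given $\omega$, terms of different degrees are orthogonal, and terms of degree $q$ are paired by $\mathsf r(\tau)^{\otimes q}$. Therefore
\[
|\langle k,\kappa(\tau)k\rangle|\le\sum_{p,p'=1}^{2M}\Bigl(|\mathsf r_{pp'}(\tau)|\,|\langle\alpha_p,\kappa(\tau)\alpha_{p'}\rangle|+|\mathsf r_{pp'}(\tau)|^2\Bigr).
\]
Each factor on the right is a tempered matrix coefficient of vectors of norm at most $1$. By Lemma \ref{L:decay}, the right side of \eqref{E:ue} is at most $CM^2N^{-1}\log^2N$.
\end{proof}

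Put $\tilde L=\Re\mu(g)$. This is a linear function of $\mu_o$ with bounded coefficient vector, and $\|\tilde L-L\|\le C\eta$. Let $V_s=\Cov(\tilde L,\mu_o\,|\,Y_o)\in\R^{2M}$, and put $s_0=\ell^{-3}$.

\begin{lemma}\label{L:deterministic}
As $\eta\to0$, we have $\int_{s_0}^S\|V_s-\EE V_s\|^2\,ds\to0$.
\end{lemma}

\begin{proof}
Write $\hat L^0=\Psi(Y_o)$. Given $Y_o=y$, the law of $\mu_o$ is its prior law tilted by $\exp(\sqrt s\,y\cdot\mu_o-s|\mu_o|^2/2)$. Hence $\nabla\Psi(Y_o)=\sqrt s\,V_s$, and $\nabla^2\Psi(Y_o)$ is $s$ times the conditional third central moment of $(\tilde L,\mu_o,\mu_o)$. Since
\[
\mu_o-\EE[\mu_o|Y_o]=-s^{-1/2}\bigl(\xi_o-\EE[\xi_o|Y_o]\bigr),
\]
Gaussian moment bounds give
\begin{equation}\label{E:smooth}
\|\nabla\Psi(Y_o)\|+\|\nabla^2\Psi(Y_o)\|\le Cs^{-1/2}M^{3/2}.
\end{equation}

Let
\[
k=\hat L^0-\EE[\hat L^0|\omega]-\EE[\nabla\Psi(Y_o)]\cdot\xi_o.
\]
By Gaussian integration by parts, $k$ satisfies the hypothesis of Lemma \ref{L:chaos} and $\|k\|^2=\EE[k\hat L^0]$. Apply that lemma with $m=\hat\mu^0$, which has norm at most $\sqrt M$. We get
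\[
\|k\|\le\|\hat L^0-\Re(\bar A\hat\mu^0)(g)\|+CM^{3/2}N^{-1/2}\log N.
\]
By Lemma \ref{L:fixed}, $\int_0^S\|k\|\,ds\le\eta^{c'}$ for some $c'>0$.

The gradient of $k$ in $\xi_o$ is $\sqrt s\,(V_s-\EE V_s)$. If $k_q$ is the Hermite component of degree $q$, then
\[
\|\nabla k\|^2=\sum_qq\|k_q\|^2\le\|k\|\Bigl(\sum_qq^2\|k_q\|^2\Bigr)^{1/2}=\|k\|\bigl(\|\nabla k\|^2+\|\nabla^2k\|^2\bigr)^{1/2}.
\]
By \eqref{E:smooth}, the integral in the lemma is at most $Cs_0^{-3/2}M^{3/2}\eta^{c'}$, which tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:typical}}

Let $\mathsf B$ be a Brownian motion in $\R^{2M}$ independent of $\omega$, and put $Z_s=s\mu_o+\mathsf B_s$. The value $Z_s$ is a sufficient statistic for the path up to time $s$, and $(\omega,Z_s/\sqrt s)$ has the law of $(\omega,Y_o)$. We now realize $V_s$ as $\Cov(\tilde L,\mu_o|Z_s)$, and put $L_s=\EE[\tilde L|Z_s]$. The innovation process
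\[
\mathsf B'_s=Z_s-\int_0^s\EE[\mu_o|Z_t]\,dt
\]
is a Brownian motion, and the filtering equation \cite[Chapter 8]{LiSh} reads $dL_s=V_s\cdot d\mathsf B'_s$ for $s>0$. (It also follows by applying It\^o's formula to the tilted law above.) Thus
\[
L=\int_{s_0}^S\EE V_s\cdot d\mathsf B'_s+\int_{s_0}^S(V_s-\EE V_s)\cdot d\mathsf B'_s+L_{s_0}+(L-L_S).
\]

The first term is a centered Gaussian. The second tends to $0$ in $L^2$ as $\eta\to0$, by Lemma \ref{L:deterministic}.

For the third, the mutual information between $\omega$ and $Z_{s_0}$ is at most $s_0M/2$, which tends to $0$. By Pinsker's inequality, the law of $(L,Z_{s_0})$ is within $o(1)$ of a product law in total variation. Since $L$ is a fixed integrable variable of mean zero, $\EE[L|Z_{s_0}]\to0$ in $L^1$. So $L_{s_0}\to0$ in $L^1$.

For the last, estimating $\mu_o$ by $Z_S/S$ shows that $\|L-L_S\|\le C\eta+\|g\|S^{-1/2}$.

Letting $\eta\to0$ and then $S\to\infty$, we see that the law of $L$ is a limit of centered Gaussian laws. So $\varphi$ is a centered Gaussian field, and Proposition \ref{P:cov} identifies its covariance.\qed

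\section{Proofs of the main theorems}\label{S:proofs}

It remains to check that the processes in the introduction give typical waves.

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $\mathcal G_n$ from Fact \ref{F:good}, and write $X_n=X_{\rho_n}$. By (G2), $X_n$ is connected for large $n$. Its punctures correspond to the cycles of finitely many permutations $\rho_n(\g)$ with $\g$ parabolic. By (G1), applied to the powers of these elements, there are $o(n)$ punctures. In particular $\overline X_{\rho_n}$ is hyperbolic for large $n$.

On $X_n$, write the area form of $S_n$ as $w$ times that of $X_n$. The Schwarz--Pick lemma gives $0<w\le1$, and the Gauss--Bonnet formula gives $\int_{X_n}(1-w)=o(n)$. The Laplacians satisfy $\Delta_{X_n}=w\Delta_{S_n}$, and the two Dirichlet energies agree.

For $i\in[n]$, let $\psi_{n,i}$ and $w_i$ be the lifts of $\psi_n$ and $w$ to the sheet $\HH\times\{i\}$. Let $B\subset\HH$ be a disc and let $i$ be uniform. Then
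\[
\EE\int_B\bigl(w_i\psi_{n,i}^2+|\nabla\psi_{n,i}|^2+|\Delta\psi_{n,i}|^2\bigr)=O(1),\qquad
\EE\int_B\bigl(1-w_i+|\Delta\psi_{n,i}-\lambda w_i\psi_{n,i}|^2\bigr)\to0.
\]
With probability tending to $1$, we have $w_i\ge1/2$ on half of $B$. The Poincar\'e inequality and interior elliptic estimates then bound $\psi_{n,i}$ in probability in $H^2$ on smaller discs. Since $H^2$ embeds compactly in the continuous functions, the laws of $\psi_{n,i}$ are tight in $C(\HH)$.

Let $\varphi$ be the coordinate process of a subsequential limit. Its law is $\G$-invariant, $\Delta\varphi=\lambda\varphi$, and Fatou's lemma gives $\EE\int_{\mathcal D}\varphi^2\le\area(X)$. If $u$ is finite-valued and its level sets have null boundary, then $i\mapsto u(\psi_{n,i})$ models $u$. So the action is typical. The mean $f=\EE\varphi$ is an eigenfunction in $L^2(X)$, and $\varphi-f$ is a typical wave. By Theorem \ref{T:typical}, $\varphi$ has the law of $f+\sigma W_\lambda$.

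The local law of $\psi_n$ on $X_n$ is the law of $x\mapsto\psi_{n,i}(hx)$, where $h$ is independent of $i$ and uniform in a fundamental domain for $\G$ in $G$. Since $W_\lambda$ is $G$-invariant, these laws converge to the stated limit.

The local laws on $S_n$ have the same limit. Indeed, the two normalized area measures are $o(1)$ apart in total variation. At a chosen tangent vector, the inclusion $X_n\to S_n$ lifts to a holomorphic self-map of the disc that fixes $0$ and has derivative $\sqrt w$ there. This derivative tends to $1$ in probability. By the Schwarz lemma and normality, the lift tends to the identity in probability, uniformly on compact sets.

Finally, at a fixed point the limit has second moment $\|f\|_2^2/\area(X)+\sigma^2$, while each local law has second moment $1$. This gives the inequality, with equality exactly under uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:poisson}]
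As observed in \cite[\S6.1]{BMP}, restricting a Poisson process to the translates of a fundamental domain identifies it with a Bernoulli shift over $\G$. So the law of $\varphi$ is a weak limit of Bernoulli factors.

A finite-valued Bernoulli factor has a model along any sequence satisfying (G1): approximate it by a function of finitely many labels, and apply this function to independent labels on $[n]$. If $u$ is finite-valued and its level sets have null boundary for the law of $\varphi$, then $(\kappa(\g)u)_\g$ is a weak limit of such factors, so $u$ has a model too. Thus the action is typical. The mean of $\varphi$ is a constant solution of $\Delta f=\lambda f$, so it is zero. Theorem \ref{T:typical} now applies.
\end{proof}

\section{Open questions}\label{S:open}

For random covers, the part of Berry's prediction that Theorem \ref{T:main} leaves open is the conservation of mass.

\begin{question}
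Let $\psi_n$ be exact normalized eigenfunctions of the random surfaces $\overline X_{\rho_n}$, with eigenvalues tending to $\lambda>1/4$. Are the functions $\psi_n^2$ uniformly integrable?
\end{question}

A bound on the average of $|\psi_n|^p$ for a single $p>2$ would suffice.

We used $\nu>0$ in Proposition \ref{P:cov} and in Lemma \ref{L:holder}.

\begin{question}
Do Theorems \ref{T:main} and \ref{T:poisson} hold at $\lambda=1/4$?
\end{question}

The randomness of the surface enters only through (G1)--(G3), but the count (G3) relies on $\G$ being free.

\begin{question}
Does the analogue of Theorem \ref{T:main} hold for random covers of a closed surface, or for Weil--Petersson random surfaces?
\end{question}

\end{document}
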